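\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb}
\def\eps{\varepsilon}
\def\R{{\mathbb R}}\def\N{{\mathbb N}}\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}\def\T{{\mathbb T}}
\def\e{{\rm e}}\def\A{{\mathcal A}}\def\Av{{\rm Av}}
\def\Im{{\rm Im}\,}\def\Re{{\rm Re}\,}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[The skew-shift at weak coupling]{Codimension one crossings and the Lyapunov exponent of the skew-shift at weak coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Lyapunov exponent $L$ of the Schr\"odinger operator with skew-shift potential as the coupling $\lambda$ tends to zero. This potential has been expected to obey the law $L\sim C\lambda^2$ of random potentials. We disprove this for almost every frequency: at the band centre, and at every energy of $(-2,2)$ outside a countable set, $\lambda^{-2}L$ has lower limit zero and positive upper limit. We also prove that, at arbitrarily weak coupling and for explicit frequencies, $L$ is positive on whole intervals of energies. Both results come from asymptotic formulae for $L$ near rational frequencies, where the transfer matrices pass slowly through a sequence of codimension one crossings.
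\end{abstract}

\maketitle

\section{Introduction}

We consider on $\ell^2(\Z)$ the Schr\"odinger operator
\begin{equation}\label{operator}
(H\psi)_n=\psi_{n+1}+\psi_{n-1}+2\lambda\cos(2\pi x_n)\,\psi_n,\qquad x_n=x+ny+\tfrac{n(n-1)}2\,\omega,
\end{equation}
with coupling $\lambda>0$ and irrational frequency $\omega$. The phase $x_n$ is the first component of $T^n(x,y)$, where $T(x,y)=(x+y,y+\omega)$ is the skew-shift of $\T^2=(\R/\Z)^2$. If $M_n(x,y)$ is the transfer matrix of the equation $H\psi=E\psi$ over $n$ sites, the Lyapunov exponent is
\[
L(\lambda,\omega,E)=\lim_{n\to\infty}\frac1n\int_{\T^2}\log\|M_n(x,y)\|\,dx\,dy .
\]

\medskip
The question we address is the behaviour of $L$ as $\lambda\to0$, for $E$ in the free band $(-2,2)$. If the $x_n$ are replaced by independent uniform variables, the answer is the Figotin--Pastur law~\cite{PF}
\begin{equation}\label{FP}
L\sim\frac{\lambda^2}{4-E^2},
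\end{equation}
with a different positive constant at $E=0$. Laws of this type hold for strongly mixing deterministic potentials, see V.~Chulaevsky and T.~Spencer~\cite{CS} and J.~Bourgain and W.~Schlag~\cite{BS}. The skew-shift has zero entropy, but the values of its potential are uncorrelated, and it is the standard example of a pseudo-random model. M.~Griniasty, N.~Brenner and S.~Fishman~\cite{GF,BF} predicted that it shares the weak coupling behaviour of the random one. More recently, R.~Han, M.~Lemm and W.~Schlag~\cite{HLS2} gave second order perturbative evidence for $L\sim C\lambda^2$ at $E=0$.

\medskip
Most rigorous results concern strong coupling. M.~Herman's bound~\cite{He} gives $L\ge\log\lambda$, and J.~Bourgain, M.~Goldstein and W.~Schlag~\cite{BGS} proved localization for large $\lambda$ and most parameters. It is conjectured that $L>0$ for all $\lambda>0$ and all $E$; see \cite[Chapter~15]{Bbook}, and \cite{HLS1} for a finite size criterion. At weak coupling, J.~Bourgain~\cite{B1,B2} obtained positivity after removing small sets of parameters, energies included, as well as some point spectrum for small frequencies. H.~Kr\"uger~\cite{Kr} treated most energies for skew-shifts of high dimension. To our knowledge, no lower bound at weak coupling was available at a prescribed energy of $(-2,2)$, and the validity of~\eqref{FP} was open.

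\medskip
We prove that the law fails, and that even the weaker bound $L\ge c\lambda^2$ fails.

\begin{theorem}\label{thm:intro}
Let $E=2\cos\pi\theta$ with $0<\theta<1$. For Lebesgue almost every $\omega$ the following holds.
\begin{enumerate}
\item $\limsup_{\lambda\to0}\lambda^{-2}L(\lambda,\omega,E)>0$. If $E\ne0$, then $(4-E^2)^{-1}$ is a limit point of $\lambda^{-2}L$.
\item If $\theta$ is irrational or has even reduced denominator, in particular if $E=0$, then
\[
\liminf_{\lambda\to0}\lambda^{-2}L(\lambda,\omega,E)=0 .
\]
\end{enumerate}
\end{theorem}

We also obtain a statement that is uniform in the energy. For every compact $I\subset(-2,2)\setminus\{0\}$ and every small $\lambda$, there is an explicit set of frequencies of positive measure for which $L\ge c\lambda^2$ on all of $I$ (Corollary~\ref{cor:small}).

\medskip
The method is the one that C.~Fermanian Kammerer, C.~Lasser and D.~Robert~\cite{FLR} devised for wave packets at a codimension one eigenvalue crossing. Outside a boundary layer, they decouple the modes with a superadiabatic corrector whose size is the inverse of the gap. Inside the layer, Duhamel's formula produces an explicit transfer operator, given by a Fresnel integral. The width of the layer is chosen to balance the two errors.

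This scheme applies to~\eqref{operator} for the following reason. If $\omega=p/q+\eps/q^2$, the product of $q$ consecutive transfer matrices depends on a variable that moves at speed $\eps$. In each period of this variable, the two free waves are coupled at two transversal crossings. We compute the transfer matrices of these crossings in terms of an effective coupling $\gamma$, proportional to $\lambda\sqrt{q/\eps}$. When the two crossings are separated, they amplify solutions by about $\e^{\gamma^2}$ per period, which reproduces~\eqref{FP}. When they coincide, the Duhamel terms commute, and the amplification is only $\e^{O(\gamma)}$. A typical frequency meets both situations infinitely often as $\lambda\to0$.

\medskip
Two further ingredients are needed. For a typical frequency, $q$ is exponentially large in $1/\eps$, so that all estimates have to be uniform in $q$. We achieve this with bounds for quadratic exponential sums in the tradition of G.~H.~Hardy and J.~E.~Littlewood~\cite{HL}, see also~\cite{FK,CM}. We then pass from finitely many crossings to infinitely many by a scale invariant version of the induction of~\cite{BGS}. Let us add that the picture of localization by successive resonances, and the special role of the band centre, go back to D.~J.~Thouless~\cite{Th}, who discussed phases $n^\nu$ with $1<\nu<2$.

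\medskip
We do not prove the positivity conjecture for all couplings. Our results also leave open the limit $\lambda\to0$ at a fixed badly approximable frequency, such as the golden mean.

\section{Preliminary results}

We write $e(t)=\e^{2\pi it}$ and $|t|_\T={\rm dist}(t,\Z)$. Matrices carry the operator norm, and in ordered products the later factors stand on the left.

\subsection{Transfer matrices in the frame of the free waves}
Let $E=2\cos\pi\theta$ with $0<\theta<1$, and set
\[
\mu=\frac{\lambda}{\sqrt{4-E^2}},\qquad
R(\phi)=\begin{pmatrix}\e^{i\phi}&0\\0&\e^{-i\phi}\end{pmatrix},\qquad
\Lambda(r)=\begin{pmatrix}\cosh r&\sinh r\\ \sinh r&\cosh r\end{pmatrix},
\]
\[
N_0=\begin{pmatrix}i&0\\0&-i\end{pmatrix},\qquad
N_{-1}=\begin{pmatrix}0&i\\0&0\end{pmatrix},\qquad
N_{1}=\begin{pmatrix}0&0\\-i&0\end{pmatrix}.
\]
We express transfer matrices in the basis $(1,\e^{-i\pi\theta})$, $(1,\e^{i\pi\theta})$, which does not affect $L$. The map $(\psi_n,\psi_{n-1})\mapsto(\psi_{n+1},\psi_n)$ becomes $R(\pi\theta)\big(1+2\mu\cos(2\pi x_n)(N_{-1}+N_0+N_1)\big)$. Hence
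\begin{equation}\label{def:X}
M_n=R(n\pi\theta)\prod_{a=0}^{n-1}(1+X_a),\qquad
X_a=\mu\sum_{\sigma=\pm1}\ \sum_{\tau=0,\pm1}e(\sigma x_a+\tau\theta a)\,N_\tau ,
\end{equation}
and $X_a^2=0$. The matrix $M_n$ is entire in $(x,y)$, has determinant one, and satisfies $M_{n+m}=(M_n\circ T^m)M_m$. For real $(x,y)$ we have $X_a\in\mathfrak{su}(1,1)$ and $M_n\in SU(1,1)$.

\subsection{Rational approximations of the frequency}
We shall use a good rational approximation of $\omega$ that is neither preceded nor followed by very good ones.

\begin{definition}
Let $0<\eps\le1/100$. A reduced fraction $p/q$ is an {\rm $\eps$-approximant} of $\omega$ if $\omega=p/q+\eps/q^2$ and, with $P=\lceil q/\eps\rceil$,
\begin{align}
|l\omega|_\T&\ge\tfrac1{80}\,l^{-1}(l/q)^{1/10}&&\text{for }1\le l<q,\label{D1}\\
|l\omega|_\T&\ge\tfrac1{80}\,P^{-1}(1+l/P)^{-3/2}&&\text{for }l\ge1.\label{D2}
\end{align}
\end{definition}

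Let $\mathcal D$ be the set of $\xi\in\R$ such that $|r\xi|_\T\ge r^{-3/2}/20$ for all $r\in\N$. It is $1$-periodic and fills more than half of each period. The next lemma is proved in Appendix~\ref{app:arith}.

\begin{lemma}\label{lem:arith}
\begin{enumerate}
\item If $0<\omega\le1/100$ and $1/\omega\in\mathcal D$, then $0/1$ is an $\omega$-approximant of $\omega$.
\item Let $\mathcal B\subset\N$ have positive density and let $0<\eps_0\le1/100$. Denote by $\Omega_Q$ the set of $\omega$ that have an $\eps$-approximant with $\eps\in[\eps_0/2,\eps_0]$ and $q\in\mathcal B\cap[Q,2Q]$. Then almost every $\omega$ belongs to $\Omega_Q$ for infinitely many $Q\in\N$.
\end{enumerate}
\end{lemma}

\subsection{Duhamel's formula for oscillating perturbations}

\begin{lemma}\label{lem:duhamel}
Let $Z_j,W_j$ be matrices indexed by a finite interval $J\subset\Z$, and let $A,B\ge1$. Assume that $\sum_J(\|Z_j\|+\|W_j\|)\le A$ and that, for all subintervals $J'\subset J$,
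\[
\Big\|\prod_{J'}(1+Z_j)\Big\|\le B,\qquad \Big\|\sum_{J'}W_j\Big\|\le s\le\frac1{2A}.
\]
Then $\|\prod_J(1+Z_j+W_j)-\prod_J(1+Z_j)\|\le C_B\,sA$.
\end{lemma}

\begin{proof}
With $S_j=\sum_{k<j}W_k$ we have
\[
(1+Z_j+W_j)(1+S_j)=(1+S_{j+1})(1+Z_j)+(Z_j+W_j)S_j-S_{j+1}Z_j .
\]
Thus $(1+S_{j+1})^{-1}(1+Z_j+W_j)(1+S_j)=1+Z_j+W_j'$ with $\sum\|W_j'\|\le4sA$. Expanding in powers of $W'$, we see that $\prod(1+Z_j+W_j')$ differs from $\prod(1+Z_j)$ by at most $B(\e^{4BsA}-1)$. Undoing the conjugation costs $O_B(s)$.
\end{proof}

\section{Precise statement of the results}

From now on, $p/q$ is an $\eps$-approximant of $\omega$. The two effective parameters are
\[
\gamma=\mu\sqrt{q/\eps}\qquad\text{and}\qquad\vartheta=q\theta .
\]
We let $\gamma$ vary in a fixed interval $[3,\gamma_1]$ and take $\eps$ small.

\subsection{The slow system and its crossings}
We shall need complex phases. Until the end of Section~\ref{sec:inside} we assume that
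\begin{equation}\label{hyp:complex}
|\Im y|\le1/P,\qquad |\Im x_a|\le3\quad\text{for all sites $a$ under consideration.}
\end{equation}
We group the sites into blocks of length $q$ and set
\[
B_j=\prod_{a=qj}^{qj+q-1}(1+X_a),\qquad \xi_j=x_{qj},\qquad \eta_j=q\,\Re y+\tfrac{q(q-1)}2\,\omega+\eps j .
\]
These variables follow a skew-shift with the small frequency $\eps$:
\begin{equation}\label{slow}
\eta_{j+1}=\eta_j+\eps,\qquad \xi_{j+1}\equiv\xi_j+\eta_j+iq\,\Im y\pmod 1,\qquad |q\,\Im y|\le\eps .
\end{equation}

\begin{proposition}\label{prop:block}
The product of the $1+X_a$ over a subinterval of a block is $1+O(\sqrt\eps)$, and
\[
B_j=\exp(\sqrt\eps F_j)+\eps G_j+O(\eps^{3/2}).
\]
Here $F_j$ and $G_j$ are the values at $(\xi,\phi,\eta)=(\xi_j,\vartheta j,\eta_j)$ of functions
\begin{align*}
F&=\gamma\sum_{\sigma=\pm1}\ \sum_{\tau=0,\pm1}g_\sigma(\eta+\sigma\tau\vartheta)\,e(\sigma\xi+\tau\phi)N_\tau,\\
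G&=\sum_{\sigma=0,\pm2}\ \sum_{\tau=0,\pm1}G_{\sigma,\tau}(\eta)\,e(\sigma\xi+\tau\phi)N_\tau,
\end{align*}
which belong to $\mathfrak{su}(1,1)$ for real arguments. The coefficients $g_\sigma$ and $G_{\sigma,\tau}$ do not depend on $(x,y)$. They are $O(1)$ on $\R$, and so are their first derivatives. Moreover, $g_{-1}=\overline{g_1}$ on $\R$ and $|g_1|=1+O(\eps)$ on $\Z$. The implied constants depend only on $\gamma_1$.
\end{proposition}

The proof is in Appendix~\ref{app:weyl}. By~\eqref{slow}, the term $(\sigma,\tau)$ of $F_j$ oscillates with frequency $\sigma\eta_j+\tau\vartheta$. This frequency is the eigenvalue gap of the problem. It vanishes modulo $1$, and does so transversally, on the crossing set
\[
\Upsilon=\Z\cup(\Z+\vartheta)\cup(\Z-\vartheta).
\]
At the points of $\Z$ the resonant terms are diagonal, and we speak of \emph{forward crossings}. At the points of $\Z\pm\vartheta$ they exchange the two free waves, and we speak of \emph{backward crossings}.

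\subsection{Main result: the Lyapunov exponent near a rational frequency}

\begin{assumption}\label{hyp:cross}
One of the following holds, where $\kappa>0$ is fixed.
\begin{enumerate}
\item[a)] {\rm Separated crossings:} $|2\vartheta|_\T\ge\kappa$. We then set $\Gamma=\gamma^2$.
\item[b)] {\rm Merged crossings:} $|\vartheta-\frac12|_\T\le\eps$. We then set $\Gamma=4\gamma/\pi$.
\end{enumerate}
\end{assumption}

\begin{theorem}\label{thm:main}
For every $\alpha>0$ there exists $\gamma_0\ge3$ with the following property. For all $\gamma_1\ge\gamma_0$ and $\kappa>0$ there exists $\eps_0\in(0,1/100]$ such that, if $p/q$ is an $\eps$-approximant of $\omega$ with $\eps\le\eps_0$, if $\gamma_0\le\gamma\le\gamma_1$, and if Assumption~\ref{hyp:cross} holds, then
\[
\Big|\frac{q}{\eps\,\Gamma}\,L(\lambda,\omega,E)-1\Big|\le\alpha .
\]
\end{theorem}

In other words, up to the relative error $\alpha$,
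\begin{equation}\label{twolaws}
L=\frac{\lambda^2}{4-E^2}\quad\text{in case a)},\qquad\qquad
L=\frac4{\pi\gamma}\cdot\frac{\lambda^2}{4-E^2}\quad\text{in case b)}.
\end{equation}
It is essential for Theorem~\ref{thm:intro} that $\eps_0$ does not depend on $q$. The case $q=1$ gives the following.

\begin{corollary}[Positivity on intervals]\label{cor:small}
Let $\alpha>0$ and let $I\subset(-2,2)\setminus\{0\}$ be compact. There exists $K_0$ such that for every $K\ge K_0$ there is $\lambda_0>0$ with the following property. If $\lambda\le\lambda_0$, $K_0\,\omega\le\lambda^2\le K\omega$ and $1/\omega\in\mathcal D$, then
\[
\sup_{E\in I}\Big|\frac{4-E^2}{\lambda^2}\,L(\lambda,\omega,E)-1\Big|\le\alpha
\qquad\text{and}\qquad
\Big|\frac{\pi}{2\lambda\sqrt\omega}\,L(\lambda,\omega,0)-1\Big|\le\alpha .
\]
\end{corollary}

For example, $1/\omega$ may be any integer translate of the golden mean in the stated range.

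\subsection{Organization of the paper}
Section~\ref{sec:outside} treats the blocks that stay away from $\Upsilon$. Section~\ref{sec:inside} treats the boundary layers and describes the growth over a bounded number of periods. Section~\ref{sec:multi} extends this description to all scales and completes the proofs. The appendices deal with exponential sums, approximants, the Landau--Zener system, and subharmonic functions.

In Sections~\ref{sec:outside} and~\ref{sec:inside}, Assumption~\ref{hyp:cross} holds. Unless they are called absolute, constants there may depend on $\gamma_1$ and $\kappa$. They never depend on $p,q,x,y$.

\section{Adiabatic decoupling between the crossings}\label{sec:outside}

Set $d_j={\rm dist}(\eta_j,\Upsilon)$. A boundary layer of width $\delta$ will produce an error $\sqrt\eps\,\delta^{-1}|\log\eps|$ outside and an error $\delta^3/\eps$ inside. We therefore fix
\[
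\delta=\eps^{3/8}.
\]

\begin{proposition}\label{prop:outside}
Let $J$ be an interval of indices on which $d_j\ge\delta$. There is a real number $\phi_J$, independent of $x$, such that
\[
\prod_{j\in J}B_j=R(\phi_J)+O(\eps^{1/8}|\log\eps|).
\]
\end{proposition}

\begin{proof}
The points $\eta_j$, $j\in J$, lie between two consecutive points of $\Upsilon$. Hence $|J|\le1/\eps$, and
\begin{equation}\label{sums}
\sum_J\eps\, d_j^{-1}=O(|\log\eps|),\qquad\sum_J\eps\, d_j^{-2}=O(\delta^{-1}).
\end{equation}
We introduce the superadiabatic corrector
\begin{equation}\label{def:corr}
\mathbb P(\xi,\phi,\eta)=\gamma\sum_{\sigma,\tau}\frac{g_\sigma(\eta+\sigma\tau\vartheta)}{e(\sigma\eta+\tau\vartheta)-1}\,e(\sigma\xi+\tau\phi)N_\tau,\qquad \mathbb P_j=\mathbb P(\xi_j,\vartheta j,\eta_j).
\end{equation}
For real arguments, the scalar factors of the terms $(\sigma,\tau)$ and $(-\sigma,-\tau)$ are conjugate, so that $\mathbb P\in\mathfrak{su}(1,1)$. By~\eqref{slow},
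\[
\mathbb P_j=O(d_j^{-1}),\qquad \mathbb P_{j+1}=\mathbb P_j+F_j+O(\eps d_j^{-2}).
\]
For small matrices $a$ and $b$ one has $\e^{-a-b}\e^b\e^a=1+\frac12[b,a]+O(\|b\|(\|a\|+\|b\|)^2)$; the factor $\|b\|$ is present because the left-hand side equals $1$ when $b=0$. Taking $a=\sqrt\eps\,\mathbb P_j$ and $b=\sqrt\eps F_j$, we obtain
\begin{equation}\label{conj}
\e^{-\sqrt\eps\,\mathbb P_{j+1}}B_j\,\e^{\sqrt\eps\,\mathbb P_j}=1+\eps\widetilde G_j+O(\eps^{3/2}d_j^{-2}),\qquad\widetilde G=G+\tfrac12[F,\mathbb P].
\end{equation}
For $\tau\ne\tau'$, the commutator $[N_\tau,N_{\tau'}]$ is a multiple of $N_{\tau+\tau'}$. Thus $\widetilde G$ has the same form as $G$. At distance $d$ from $\Upsilon$, its coefficients $\widetilde G_{\sigma,\tau}$ are $O(d^{-1})$ and their derivatives are $O(d^{-2})$. The matrix $\widetilde G_{0,0}N_0$ is the average of $\widetilde G$ over real $(\xi,\phi)$. It therefore lies in $\mathfrak{su}(1,1)$, which means that $\widetilde G_{0,0}$ is real.

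We write the right-hand side of~\eqref{conj} as $1+Z_j+W_j$ with $1+Z_j=R(\eps\widetilde G_{0,0}(\eta_j))$, and estimate the partial sums of $W_j$. The sequence $\Re\xi_j$ is quadratic in $j$ with second difference $\eps$ modulo $1$, while $\Im\xi_j$ is monotone and bounded. By van der Corput's second derivative test, the partial sums of $e(\pm2\xi_j+\tau\vartheta j)$ in $J$ are $O(\eps^{-1/2})$. Those of $e(\pm\vartheta j)$ are $O(1)$, since $|\vartheta|_\T$ is bounded below in both cases of Assumption~\ref{hyp:cross}. The weights $\eps\widetilde G_{\sigma,\tau}(\eta_j)$ have supremum and total variation $O(\eps/\delta)$. By~\eqref{sums}, the remainders add up to $O(\sqrt\eps/\delta)$.

Lemma~\ref{lem:duhamel} thus applies with $B=1$, $s=O(\sqrt\eps/\delta)$ and $A=O(|\log\eps|)$. The conjugating factors at the two ends of $J$ are $1+O(\sqrt\eps/\delta)$. This proves the claim with $\phi_J=\eps\sum_J\widetilde G_{0,0}(\eta_j)$.
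\end{proof}

\section{Analysis in the crossing layers}\label{sec:inside}

\subsection{Reduction to a model equation}
A \emph{layer} is a maximal interval of indices on which $d_j<\delta$. For small $\eps$, each layer satisfies $|\eta_j-c|\le2\delta$ for some $c\in\Upsilon$. We call $(\sigma,\tau)$ \emph{resonant} if $|\sigma c+\tau\vartheta|_\T\le2\eps$. For the other pairs, this distance is bounded below independently of $\eps$. We set $t_j=(\eta_j-c)/\sqrt\eps$.

\begin{proposition}\label{prop:inside}
Let $[j_0,j_1)$ be contained in a layer, and let $\zeta=\xi_{j_0}-t_{j_0}^2/2$. There are numbers $v_{\sigma,\tau}=\overline{v_{-\sigma,-\tau}}$ of modulus one, independent of $x$, such that
\[
\prod_{j_0\le j<j_1}B_j=U(t_{j_1},t_{j_0})+O(\eps^{1/8}),
\]
where $U$ is the propagator of the equation $Y'=\A(t)Y$ with
\[
\A(t)=\gamma\sum_{(\sigma,\tau)\ {\rm resonant}}v_{\sigma,\tau}\,e\big(\sigma(\zeta+t^2/2)\big)N_\tau .
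\]
\end{proposition}

\begin{proof}
There are $O(\delta/\eps)$ indices, and $(t_{j+1}^2-t_j^2)/2=\eta_j-c+\eps/2$. So~\eqref{slow} gives
\[
\xi_j\equiv\zeta+c(j-j_0)+t_j^2/2+O(\delta)\pmod1 .
\]
For a resonant pair, $e((\sigma c+\tau\vartheta)(j-j_0))=1+O(\delta)$. Moreover, $\eta_j+\sigma\tau\vartheta$ stays within $O(\delta)$ of a fixed integer, where $|g_\sigma|=1+O(\eps)$. The resonant part of $F_j$ is therefore $\A(t_j)+O(\delta)$ for suitable $v_{\sigma,\tau}$. The non-resonant part equals $\mathbb P'_{j+1}-\mathbb P'_j+O(\eps)$, where $\mathbb P'=O(1)$ consists of the non-resonant terms of~\eqref{def:corr}.

Set $1+Z_j=U(t_{j+1},t_j)$. Since $|t_j|\le2\delta/\sqrt\eps$, we have $Z_j=\sqrt\eps\,\A(t_j)+O(\sqrt\eps\,\delta)$. Hence $B_j=1+Z_j+W_j$ with
\[
W_j=\sqrt\eps\,(\mathbb P'_{j+1}-\mathbb P'_j)+O(\sqrt\eps\,\delta).
\]
We check in the next subsection that $U(t,t')$ is bounded uniformly in $t$ and $t'$. Lemma~\ref{lem:duhamel} then applies with $s=O(\delta^2/\sqrt\eps)$ and $A=O(\delta/\sqrt\eps)$, and the error is $O(\delta^3/\eps)=O(\eps^{1/8})$.
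\end{proof}

\subsection{The transfer matrices}\label{sec:transfer}
The first Duhamel term of $U$ involves the Fresnel integral $\int_\R e(t^2/2)\,dt=e(1/8)$, which is the transfer operator $\mathcal T_{\pi,0,0}$ of~\cite{FLR}. Here the coupling is of order $\sqrt\eps$ instead of $\eps$, so the whole series has to be summed. There are three cases.

In each of them, $\zeta'-\zeta$ is real and independent of $x$. The \emph{transfer matrix} is the value of $U(t_{j_1},t_{j_0})$ for a complete layer and real $(x,y)$. We give it up to $o(1)$ as $\eps\to0$. The letters $a,a'$ denote real numbers that may depend on all parameters except $x$.

\smallskip
\emph{Forward crossing.} Here $\A(t)=2\gamma\cos(2\pi\zeta'+\pi t^2)N_0$. These matrices commute, and Fresnel integrals over intervals are uniformly bounded. Thus $\|U\|\le\e^{C\gamma}$, and the transfer matrix is
\begin{equation}\label{T0}
R\big(2\gamma\cos(2\pi x+a)\big).
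\end{equation}

\emph{Separated backward crossing, $c\in\Z\pm\vartheta$.} Here $\A=R(\pm\pi\zeta')\,\A_\pm\,R(\mp\pi\zeta')$ with
\[
\A_\pm(t)=\gamma\begin{pmatrix}0&e(\pm t^2/2)\\ e(\mp t^2/2)&0\end{pmatrix}.
\]
Every element of $SU(1,1)$ has the form $R(a)\Lambda(r)R(a')$. By Lemma~\ref{lem:LZ}, $\|U\|\le\e^{C\gamma^2}$, and the transfer matrix is
\begin{equation}\label{T1}
R(a\pm\pi x)\,\Lambda(r)\,R(a'\mp\pi x),\qquad r>0,\quad\cosh r=\e^{\gamma^2/2}.
\end{equation}

\emph{Merged backward crossing.} All four pairs with $\tau\ne0$ are resonant. The two terms in each off-diagonal entry have coefficients of equal modulus, so that
\[
\A(t)=2\gamma\cos(2\pi\zeta'+\pi t^2)\begin{pmatrix}0&v\\ \bar v&0\end{pmatrix},\qquad|v|=1,
\]
with $v$ independent of $x$ and $t$. These matrices commute again. Thus $\|U\|\le\e^{C\gamma}$, and the transfer matrix is
\begin{equation}\label{T2}
R(a)\,\Lambda\big(2\gamma\cos(2\pi x+a')\big)\,R(-a).
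\end{equation}

The three bounds on $\|U\|$ hold for all pairs of times and all $(x,y)$ satisfying~\eqref{hyp:complex}, with an absolute constant $C$.

\subsection{Growth over a bounded number of periods}
For $m\in\N$ we define
\[
u_m=\frac1{m\Gamma}\log\|M_{mP}\|,\qquad\bar u_m(y)=\int_\T u_m(x,y)\,dx,\qquad L_m=\int_{\T^2}u_m .
\]

\begin{proposition}\label{prop:finite}
There is an absolute constant $C_0\ge1$ such that the following holds for every $m_1\in\N$, provided $\eps$ is small enough in terms of $m_1$, $\gamma_1$ and $\kappa$:
\begin{align}
\log\|M_n(x,y)\|&\le C_0\Gamma&&\text{for }0\le n\le P,\ |\Im x|\le2,\ |\Im y|\le1/P,\label{H1}\\
|\bar u_m(y)-1|&\le C_0\big(m^{-1}+m\gamma^{-1/2}\big)&&\text{for }1\le m\le m_1,\ y\in\T.\label{H2}
\end{align}
\end{proposition}

\begin{proof}
In this proof, implied constants are absolute. In~\eqref{def:X}, we discard the last incomplete block and split the remaining blocks into layers and intermediate zones. For $n\le mP$ there are $O(m)$ pieces. By Propositions~\ref{prop:outside} and~\ref{prop:inside}, $M_n$ equals, up to $o(1)$, a product of $O(m)$ matrices of determinant one and norm $\e^{O(\Gamma)}$. This gives~\eqref{H1}.

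Now let $(x,y)$ be real and $n=mP$. The number $k$ of complete backward layers is $2m+O(1)$ in the separated case and $m+O(1)$ in the merged case. Removing the factors before the first and after the last of these layers changes the logarithm of the norm by $O(\Gamma)$. By \eqref{T0}--\eqref{T2},
\[
\log\|M_{mP}\|=\log\big\|\Lambda(r_k)R(\Phi_{k-1})\cdots R(\Phi_1)\Lambda(r_1)\big\|+O(\Gamma),
\]
where the $r_l$ are given by~\eqref{T1} or~\eqref{T2}, and
\[
\Phi_l(x)=a_l+2\pi b_lx+2\gamma b_l'\cos(2\pi x+a_l'),\qquad b_l\in\{0,\pm1\},\quad b_l'\in\{0,1\}.
\]
In the separated case, the points of $\Z+\vartheta$ and $\Z-\vartheta$ alternate, so $b_l=\pm1$. In the merged case, a forward crossing lies between two consecutive backward layers, so $b_l'=1$. In both cases $|\Phi_l'|\ge\pi$ outside a set of measure $O(1/\gamma)$, and $\Phi_l$ has $O(1)$ intervals of monotonicity and total variation $O(\gamma)$ on $[0,1]$. Put $w=\e^{-\sqrt\gamma}$. It follows that, outside a set of $x$ of measure $O(m\gamma^{-1/2})$,
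\[
|\cos\Phi_l|\ge w,\qquad|\sin\Phi_l|\ge w,\qquad|r_l|\ge2\sqrt\gamma\qquad\text{for all }l .
\]

Fix such an $x$. Since $\Lambda(-r)=R(\pi/2)\Lambda(r)R(-\pi/2)$, we may assume that all $r_l$ are positive. In an orthonormal eigenbasis of $\Lambda$, we have $\Lambda(r)={\rm diag}(\e^r,\e^{-r})$, and the diagonal entries of $R(\Phi)$ equal $\cos\Phi$. As $8w^2\le1$, the matrix $\Lambda(r_{l+1})R(\Phi_l)$ preserves the cone $\{|z_2|\le\frac w2|z_1|\}$, and on this cone it multiplies $|z_1|$ by at least $\frac w2\e^{r_{l+1}}$. Consequently,
\[
\log\|M_{mP}\|=\sum_l|r_l|+O(\Gamma+m\sqrt\gamma).
\]
On the exceptional set, both $\log\|M_{mP}\|$ and $\sum|r_l|$ are $O(m\Gamma)$. Finally, $\int_\T|r_l|\,dx$ equals $\gamma^2/2+O(1)$ in the separated case and $4\gamma/\pi$ in the merged case, so that $\sum_l\int|r_l|\,dx=m\Gamma+O(\Gamma+m)$. Since $\Gamma\ge\gamma$, we obtain~\eqref{H2}.
\end{proof}

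\section{Passing through infinitely many crossings}\label{sec:multi}

We follow the induction of~\cite{BGS}. Since $P$ can be arbitrarily large compared with the other parameters, we measure exceptional sets in windows of length $1/P$. We say that $Y\subset\T$ is \emph{$\beta$-thin} if $|Y\cap J|\le\beta|J|$ for every interval $J$ of length $1/P$. All constants in this section are absolute.

\begin{proposition}\label{prop:multi}
There exist $n_*$ and $C$ with the following property. Assume \eqref{D2} and~\eqref{H1}. Suppose that, for some integer $n\ge n_*$,
\[
|\bar u_m(y)-1|\le3C_0/n\qquad\text{for all }y\in\T\text{ and }n\le m\le2n^{50}.
\]
Then $|PL/\Gamma-1|\le C/n$.
\end{proposition}

We shall use the avalanche principle \cite[Proposition~2.2]{GS}: if $A_1,\dots,A_k\in SL(2,\R)$ satisfy $\|A_l\|\ge\nu>k$ and $\log\|A_{l+1}\|+\log\|A_l\|-\log\|A_{l+1}A_l\|<\frac12\log\nu$ for all $l$, then
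\[
\Big|\log\|A_k\cdots A_1\|+\sum_{l=2}^{k-1}\log\|A_l\|-\sum_{l=1}^{k-1}\log\|A_{l+1}A_l\|\Big|\le\frac{Ck}\nu .
\]
It applies to $SU(1,1)$, which is unitarily conjugate to $SL(2,\R)$.

\subsection{A priori estimates}
By~\eqref{H1} and the cocycle identity, $u_m$ is continuous and plurisubharmonic, with $0\le u_m\le C_0$, on the set $\{|\Im x|\le1,\ |\Im y|\le1/(mP)\}$. On $\T^2$,
\begin{equation}\label{invariance}
|u_m\circ T^j-u_m|\le2C_0(1+j/P)/m\qquad(j\ge0).
\end{equation}
We write $\Av_Nf=(NP)^{-1}\sum_{0\le j<NP}f\circ T^j$.

\begin{lemma}\label{lem:apriori}
Let $n$ be large, $N=n^{50}$, $N'\in\{N,2N\}$ and $m\in\{n,2n,n^2\}$. Then:
\begin{enumerate}
\item $u_{N'}\le L_{n^2}+Cn^{-2}$ on $\T^2$;
\item $|\Av_{N'}\bar u_m-L_m|\le1/n$ outside a $C\e^{-cn}$-thin set.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho=n^{-2}$. Lemma~\ref{lem:sub}(1), applied in $x$ and then in $y$, gives $u_m\le\mathcal K*u_m+C\rho$ with $\mathcal K=k_\rho\otimes k_{\rho/(mP)}$. Lemma~\ref{lem:ergodic} with $D=n^4$ yields
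\begin{equation}\label{upper}
\Av_{N'}u_m\le L_m+C\rho\qquad\text{on }\T^2.
\end{equation}
Submultiplicativity of the norm and~\eqref{invariance} give $u_{N'}\le\Av_{N'}u_{n^2}+Cn^2/N'$. This proves (1).

The function $f=\Av_{N'}\bar u_m$ is subharmonic for $|\Im y|\le1/(mP)$, with $0\le f\le C_0$. On the real axis, $f\le L_m+C\rho$ by~\eqref{upper}, while $k_{\rho/(mP)}*f\ge L_m-C\rho$ by Lemma~\ref{lem:ergodic}. Since $k>0$, every interval of length $\rho/(mP)$ contains a point where $f\ge L_m-C'\rho$. Lemma~\ref{lem:sub}(2), in the variable $mPy$ and with $t=1/n$, proves (2).
\end{proof}

\subsection{The inductive step}
We say that $\mathcal H(n,\ell)$ holds if, for $m=n$ and $m=2n$,
\[
u_m\le\ell+n^{-1/100}\ \text{ on }\T^2,\qquad
\bar u_m\ge\ell-n^{-1/100}\ \text{ outside an $n^{-200}$-thin set}.
\]

\begin{lemma}\label{lem:step}
Let $n$ be large and assume $\mathcal H(n,\ell)$ with $\ell\ge1/2$. Set $N=n^{50}$ and $\ell'=2L_{2n}-L_n$. Then $\mathcal H(N,\ell')$ holds, and both $L_N$ and $L_{2N}$ equal $\ell'+O(1/n)$.
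\end{lemma}

\begin{proof}
Let $m\in\{n,2n\}$ and $\rho=n^{-1/200}$. If $\bar u_m(y)\ge\ell-\rho^2$, then the non-negative function $\ell+\rho^2-u_m(\cdot,y)$ has integral at most $2\rho^2$. Every interval of length $\rho$ thus contains a point $x$ with $u_m(x,y)\ge\ell-2\rho$. By Lemma~\ref{lem:sub}(2), $u_m(\cdot,y)\ge\ell-1/200$ outside a set of measure $C\e^{-c/\rho}$.

We apply this at the points $y+jP\omega$, $0\le j\le3N$, and use~\eqref{invariance} for the times in between. For $y$ outside an $N^{-2}$-thin set, and then for $x$ outside a set of measure $1/N$, we obtain
\[
|u_m(T^j(x,y))-\ell|\le1/100\qquad\text{for }0\le j\le3NP,\quad m\in\{n,2n\}.
\]
At such a point, let $N'\in\{n^2,N,2N\}$ and $0\le j<nP$. The avalanche principle applies to the decomposition of $M_{N'P}\circ T^j$ into $N'/n$ factors of length $nP$, with $\nu=\exp(n\Gamma(\ell-1/100))$. We average over $j$ and use~\eqref{invariance} again, which gives
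\begin{equation}\label{AP}
u_{N'}=\Av_{N'}(2u_{2n}-u_n)+O(1/n).
\end{equation}
All these functions are bounded, so integration over $\T^2$ yields $L_{N'}=\ell'+O(1/n)$.

Now let $N'\in\{N,2N\}$. By Lemma~\ref{lem:apriori}(1), $u_{N'}\le\ell'+C/n$ everywhere. Integrating~\eqref{AP} in $x$ only and using Lemma~\ref{lem:apriori}(2), we find that $\bar u_{N'}\ge\ell'-C/n$ outside a $2N^{-2}$-thin set. Such a set contains no interval of length $1/(nN'P)$. We can therefore apply Lemma~\ref{lem:sub}(2) in the variable $N'Py$, with $\rho=1/n$. It shows that $\bar u_{N'}\ge\ell'-n^{-1/2}$ outside a $C\e^{-c\sqrt n}$-thin set. Since $n^{-1/2}=N^{-1/100}$, this proves $\mathcal H(N,\ell')$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:multi}]
Set $n_0=n$, $n_{k+1}=n_k^{50}$, $\ell_1=1$, and $\ell_{k+1}=2L_{2n_k}-L_{n_k}$ for $k\ge1$. The hypothesis and Lemma~\ref{lem:apriori}(1) give $\mathcal H(n_1,1)$ and $L_{n_1},L_{2n_1}=1+O(1/n)$. As long as $\ell_k\ge1/2$, Lemma~\ref{lem:step} propagates both $\mathcal H(n_k,\ell_k)$ and the estimate $L_{n_k},L_{2n_k}=\ell_k+O(1/n_{k-1})$. The latter implies $\ell_{k+1}=\ell_k+O(1/n_{k-1})$. Hence $\ell_k=1+O(1/n)$ uniformly in $k$, and the induction never stops. Since $L_{n_k}\to PL/\Gamma$, the result follows.
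\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:intro} and of Corollary~\ref{cor:small}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $n\ge n_*$ such that the error in Proposition~\ref{prop:multi} is at most $\alpha/2$. Set $\gamma_0=n^{102}$ and $m_1=2n^{50}$. For $\gamma\ge\gamma_0$ and $n\le m\le m_1$, the right-hand side of~\eqref{H2} is at most $3C_0/n$. Propositions~\ref{prop:finite} and~\ref{prop:multi} give $|PL/\Gamma-1|\le\alpha/2$ for small $\eps$. It remains to note that $P=(q/\eps)(1+O(\eps))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
Fix $\alpha\in(0,1/2]$ and $\gamma_*\ge\gamma_0(\alpha)$. Let $\eps_0$ be given by Theorem~\ref{thm:main} for $\gamma_1=2\gamma_*$ and $\kappa=1/4$. Consider the sets
\[
\mathcal B_a=\{q:\ |2q\theta|_\T\ge1/4\},\qquad\mathcal B_b=\{q:\ |q\theta-\tfrac12|_\T\le\eps_0/2\}.
\]
The first has positive density if $\theta\ne1/2$. The second has positive density if $\theta$ is irrational or has even reduced denominator.

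Define $\lambda_Q$ by $\mu^2=\gamma_*^2\eps_0/Q$, so that $\lambda_Q\to0$. If $\omega\in\Omega_Q$ and $\lambda=\lambda_Q$, then $\gamma_*\le\gamma\le2\gamma_*$. By Lemma~\ref{lem:arith}(2) and~\eqref{twolaws}, almost every $\omega$ admits arbitrarily small couplings with
\[
|L/\mu^2-1|\le\alpha\qquad\text{if $\mathcal B_a$ has positive density,}
\]
and arbitrarily small couplings with
\[
\frac1{\pi\gamma_*}\le L/\mu^2\le\frac6{\pi\gamma_*}\qquad\text{if $\mathcal B_b$ has positive density.}
\]
We intersect these sets of full measure over countably many values $\alpha\to0$ and $\gamma_*\to\infty$. The first estimate proves (1) for $E\ne0$. The second proves (2), and also (1) for $E=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:small}]
By Lemma~\ref{lem:arith}(1), we may take $q=1$ and $\eps=\omega$. With $K_0=4\gamma_0^2$, the parameter $\gamma=\mu/\sqrt\omega$ lies in $[\gamma_0,\gamma_1]$ for all $E\in I\cup\{0\}$, where $\gamma_1$ depends on $K$ and $I$. The crossings are separated for $E\in I$, with $\kappa$ depending on $I$, and merged for $E=0$. Finally, $\omega\le\eps_0$ when $\lambda$ is small.
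\end{proof}

\appendix

\section{Quadratic exponential sums}\label{app:weyl}

We need bounds with no factor $\log q$. Smooth dyadic partitions serve this purpose in~\cite{CM}, and iterated quadratic sums are studied in~\cite{CSe}. Set $\varrho(\ell)=q^{1/2}(\ell/q)^{9/20}$.

\begin{lemma}\label{lem:weyl}
Assume~\eqref{D1}. Let $I\subset[0,q)$ be an interval of $\ell$ integers, let $\sigma,\sigma'=\pm1$, and let $|\Im\beta|,|\Im\beta'|\le1/q$. Then, with an absolute constant,
\begin{gather*}
\Big|\sum_{a\in I}e\big(\tfrac{\sigma\omega}2a^2+\beta a\big)\Big|\le C\varrho(\ell),\\
\Big|\sum_{a,b\in I,\ a<b}e\big(\tfrac{\sigma\omega}2a^2+\tfrac{\sigma'\omega}2b^2+\beta a+\beta'b\big)\Big|\le C\varrho(\ell)^2 .
\end{gather*}
\end{lemma}

\begin{proof}
A \emph{bump of length $m$} is a function $\chi$ supported in an interval of length $O(m)$, with $\chi^{(k)}=O(m^{-k})$ for $k\le2$. For real $\beta$, two summations by parts give $\sum_a\chi(a)e(\beta a)=O(m(1+m|\beta|_\T)^{-2})$. Let $1\le m\le q$. By~\eqref{D1}, any $m$ consecutive multiples of $\omega$ are $cm^{-1}(m/q)^{1/10}$-separated in $\T$. Hence
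\begin{equation}\label{count}
\sum_{|h|\le Cm}m\,(1+m|h\omega+\beta|_\T)^{-2}=O\big(m(q/m)^{1/10}\big)=O(\varrho(m)^2).
\end{equation}

On the integers, we write $1_I=\sum_k\chi_k$, using a Whitney partition that is refined towards the endpoints of $I$. Each $\chi_k$ is a bump of dyadic length $m_k\le\ell$, each length occurs $O(1)$ times, and the supporting interval of each bump meets only $O(1)$ others, which have comparable lengths. In particular, $\sum_k\varrho(m_k)=O(\varrho(\ell))$. The imaginary parts of $\beta,\beta'$ can be absorbed into the bumps, so we assume that $\beta,\beta'$ are real.

Squaring the single sum with weight $\chi_k$ and using~\eqref{count}, we see that this sum is $O(\varrho(m_k))$. This proves the first bound. For real $\beta$, the argument applies to any interval of length $O(\ell)$, and also with $2\omega$ in place of $\omega$.

In the double sum we insert $\chi_k(a)\chi_{k'}(b)$. If the supporting intervals are disjoint, the result is zero or a product of two single sums. These terms contribute $O(\varrho(\ell)^2)$ in total. Otherwise $m_k$ and $m_{k'}$ are comparable, and it suffices to prove the bound $O(\varrho(m_k)^2)$.

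If $\sigma'=-\sigma$, we put $b=a+h$. The phase is then linear in $a$, with frequency $\sigma'\omega h+\beta+\beta'$, and~\eqref{count} applies. If $\sigma'=\sigma$, we put $a=u-h$ and $b=u+h+r$, with $r\in\{0,1\}$ and $h\ge1-r$. The phase becomes $\sigma\omega(u^2+h^2)$ plus an affine function of $(u,h)$. Partial summation in $u$ and $h$ removes the weight and leaves products of two single sums with $2\omega$ in place of $\omega$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:block}]
Let $\eta=\eta_j+iq\,\Im y$. For $0\le r<q$,
\[
x_{qj+r}\equiv\xi_j+r\eta/q+\omega r(r-q)/2\pmod1 .
\]
For a subinterval $I$ of the block, let $S_I=\sum_{a\in I}X_a$ and $A_I=\sum_{a<b}X_bX_a$, with $a,b\in I$. Lemma~\ref{lem:weyl} gives $\|S_I\|\le z_I$ and $\|A_I\|\le z_I^2$, where $z_I=C\mu\varrho(|I|)\le C\gamma\sqrt\eps$. We claim that
\[
\Big\|\prod_{a\in I}(1+X_a)-1-S_I-A_I\Big\|\le100\,z_I^3
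\]
for small $\eps$, and we prove this by bisection, as in~\cite{Da}. The left-hand side vanishes for $|I|=1$. Otherwise, split $I$ into consecutive intervals $I_1,I_2$ with at most $2|I|/3$ points each. Then $S_I=S_{I_1}+S_{I_2}$ and $A_I=A_{I_1}+A_{I_2}+S_{I_2}S_{I_1}$, and
\[
z_{I_1}^3+z_{I_2}^3\le(2/3)^{7/20}z_I^3\le0.9\,z_I^3 .
\]
Multiplying the two expansions bounds the left-hand side by $90z_I^3+2z_I^3+O(z_I^4)$, which proves the claim.

For the whole block we set $\sqrt\eps F=S_I$ and $\eps G=A_I-\frac12S_I^2=\frac12\sum_{a<b}[X_b,X_a]$. These matrices have the stated form, and they lie in $\mathfrak{su}(1,1)$ for real arguments. We have
\[
g_\sigma(\eta)=q^{-1/2}\sum_{r=0}^{q-1}e\big(\sigma r\eta/q+\sigma\omega r(r-q)/2\big).
\]
By Lemma~\ref{lem:weyl}, the entire functions $g_\sigma$ and $G_{\sigma,\tau}$ are bounded for $|\Im\eta|\le1$. Cauchy's estimates bound their derivatives. Replacing $\eta$ by $\eta_j$ therefore costs $O(\eps^{3/2})$.

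Finally, let $\eta\in\Z$. Replacing $\omega$ by $p/q$ multiplies the terms of $g_1(\eta)$ by a factor $1+O(\eps)$ of total variation $O(\eps)$. By partial summation, this changes $g_1(\eta)$ by $O(\eps)$. The new summand is $q$-periodic in $r$, and its translates by $h\not\equiv0\pmod q$ are orthogonal to it, because $(p,q)=1$. The new sum thus has modulus $\sqrt q$.
\end{proof}

\section{Existence of approximants}\label{app:arith}

\begin{proof}[Proof of Lemma~\ref{lem:arith}]
We begin with~\eqref{D2}. Let $\omega=p/q+\eps/q^2$. Choose integers with $p'q-pq'=1$, and set $\xi=1/\eps-q'/q$. Every $(l,b)\in\Z^2$ can be written as $s(q,p)+r(q',p')$ with $r,s\in\Z$, and then
\[
l\omega-b=\frac\eps q(s-r\xi),\qquad l=q(s-r\xi)+\frac{rq}\eps .
\]
If $l\ge1$ and $|s-r\xi|<1$, then $0<|r|\le2(1+l/P)$. Hence $\xi\in\math\mathcal D$ implies~\eqref{D2}. For $q=1$, condition~\eqref{D1} is void, and (1) follows. For general $p/q$, the values $\eps\in[\eps_0/2,\eps_0]$ with $\xi\in\mathcal D$ form a set of measure at least $\eps_0/16$.

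We turn to~\eqref{D1}. Let $\bar p$ be the inverse of $p$ modulo $q$, and suppose that
\begin{equation}\label{pbar}
|m\bar p/q|_\T\ge m^{-10/9}/40\qquad\text{for }1\le m\le q/2 .
\end{equation}
Given $1\le l<q$, take $m=q|lp/q|_\T$. Then $l/q\ge|m\bar p/q|_\T$, which gives $|lp/q|_\T\ge\frac1{40}l^{-1}(l/q)^{1/10}$. Since $|l\omega|_\T\ge\frac12|lp/q|_\T$, condition~\eqref{D1} follows.

The mean value of $q/\varphi(q)$ is bounded, where $\varphi$ is Euler's function. So there is $b>0$ such that, for large $Q$, at least $bQ$ integers $q\in\mathcal B\cap[Q,2Q]$ satisfy $\varphi(q)\ge bq$. Fix an interval $J\subset[0,1]$ and consider such a $q$. The number of reduced residues $p$ violating~\eqref{pbar} for some $m>K$ is at most $\frac q{20}\sum_{m>K}m^{-10/9}$. We choose $K=K(J,b)$ so that this is at most $|J|\varphi(q)/16$.

The conditions with $m\le K$ confine $\bar p/q$ to a fixed finite union of intervals of measure at least $1/2$. By the Weil--Estermann bound for Kloosterman sums \cite[Corollary~11.12]{IK}, the pairs $(p/q,\bar p/q)$ become equidistributed in $\T^2$ as $q\to\infty$. For large $Q$, at least $|J|\varphi(q)/8$ fractions $p/q$ in the middle half of $J$ therefore satisfy~\eqref{pbar}.

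The intervals $p/q+[0,\eps_0/q^2]$ with $q\in[Q,2Q]$ are disjoint. We conclude that $|\Omega_Q\cap J|\ge c|J|$ for all large $Q$, where $c>0$ is independent of $J$. The $1$-periodic set $\limsup_Q\Omega_Q$ satisfies the same inequality, so it has full measure by Lebesgue's density theorem.
\end{proof}

\section{The Landau--Zener system}

The following is the $SU(1,1)$ version of the classical computation of~\cite{Ze}.

\begin{lemma}\label{lem:LZ}
The propagator of $Y'=\A_\pm Y$ satisfies $\|U(t,t')\|\le C\e^{2\gamma^2}$ with an absolute constant $C$. Moreover, $|U_{11}(t,t')|\to\e^{\gamma^2/2}$ as $t\to+\infty$ and $t'\to-\infty$, locally uniformly in $\gamma>0$.
\end{lemma}

\begin{proof}
By complex conjugation it suffices to treat $\A_+$. The functions $f=Y_1$ and $g=e(t^2/2)Y_2$ satisfy $f'=\gamma g$ and $g'=2\pi itg+\gamma f$. On $[-\gamma,\gamma]$, the norm of $Y$ changes at most by the factor $\e^{2\gamma^2}$. For $|t|\ge\gamma$, the quantity
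\[
\mathcal N=|f|^2+|g|^2-\frac{2\gamma}{\pi t}\,\Im(\bar fg)
\]
is comparable to $|Y|^2$ and satisfies $|\mathcal N'|\le\gamma t^{-2}\mathcal N$. This proves the bound.

The function $\e^{-i\pi t^2/2}f$ solves Weber's equation $w''+(\pi^2t^2+i\pi-\gamma^2)w=0$. One solution is $D_\nu(z)$, with $z=-\sqrt{2\pi}\,\e^{i\pi/4}t$ and $\nu=i\gamma^2/(2\pi)$. We use the asymptotics of $D_\nu$ from \cite[\S16.5]{WW}. As $t\to-\infty$, they give $f=z^\nu+o(1)$ with $\arg z=\pi/4$, and $f'\to0$. As $t\to+\infty$, they give $f=z^\nu+o(1)$ with $\arg z=-3\pi/4$. The limits of $|f|$ are thus $\e^{-\gamma^2/8}$ and $\e^{3\gamma^2/8}$, and their ratio is $\e^{\gamma^2/2}$.
\end{proof}

\section{Subharmonic functions and ergodic averages}

The two lemmas below are variants of tools from~\cite{GS,BGS}. We give the proofs because uniformity in $P$ is needed.

\begin{lemma}\label{lem:sub}
There is a positive probability density $k$ on $\R$, with rapidly decreasing Fourier transform, that has the following properties. Let $v$ be continuous and subharmonic on $\{|\Im z|\le1\}$, with $0\le v\le C_0$. Let $0<\rho\le1/10$ and $k_\rho=\rho^{-1}k(\cdot/\rho)$.
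\begin{enumerate}
\item On $\R$ we have $v\le k_\rho*v+C_0\rho$.
\item Suppose that $v\le\ell+A\rho$ on $\R$, and that every interval of length $\rho$ contains a point where $v\ge\ell-A\rho$. Then, for $t>0$ and every interval $J$ with $|J|\ge\rho$,
\[
|\{s\in J:\ v(s)<\ell-t\}|\le C|J|\,\e^{-ct/\rho},
\]
where $c,C>0$ depend only on $A$ and $C_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal P_h$ be the Poisson kernel of the half-plane. The maximum principle in each half of the strip gives
\begin{equation}\label{poisson}
v(s+ih)\le(\mathcal P_{|h|}*v)(s)+C_0|h| .
\end{equation}
Let $\chi$ be a smooth radial probability density supported in the unit disc. The sub-mean inequality and~\eqref{poisson} give (1), with
\[
\widehat k(\xi)=\iint\chi(s,h)\,e(-s\xi)\,\e^{-2\pi|h\xi|}\,ds\,dh .
\]
Integration by parts in $s$ shows that $\widehat k$ decreases rapidly.

For (2), let $v(s_0)\ge\ell-A\rho$. By~\eqref{poisson}, the function $f=(\ell-v)/\rho+A+4C_0$ is non-negative and superharmonic in the disc of radius $4\rho$ about $s_0$, and $f(s_0)\le C$. We use its Riesz representation in this disc. The Riesz measure $\nu$ has mass at most $C$ in the concentric disc $\Delta$ of radius $2\rho$. By Harnack's inequality,
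\[
f(s)\le C+\int_\Delta\log\frac{8\rho}{|s-z|}\,d\nu(z)\qquad\text{for }|s-s_0|\le\rho .
\]
Jensen's inequality now gives $\int_{s_0-\rho}^{s_0+\rho}\e^{cf}\,ds\le C\rho$. We conclude by covering $J$ with $O(|J|/\rho)$ such intervals.
\end{proof}

\begin{lemma}\label{lem:ergodic}
Assume~\eqref{D2}. Let $D\ge2$, and let $\mathcal K$ be a probability density on $\R^2$ with
\[
|\widehat{\mathcal K}(a,l)|\le C(1+|a|/D)^{-10}(1+|l|/(DP))^{-10}.
\]
Then, for every bounded function $f$ on $\T^2$ and every $N\ge D^{12}$,
\[
\Big\|\Av_N(\mathcal K*f)-\int_{\T^2}f\Big\|_\infty\le C'\|f\|_\infty/D .
\]
\end{lemma}

\begin{proof}
Set $S=D^{11}$ and $J=SP$. Let $\chi_j$ be probability weights proportional to $\chi(j/J)$, for a fixed non-negative $\chi\in\mathcal C_0^\infty(0,1)$. Replacing a function $g$ by $\sum\chi_j\,g\circ T^j$ changes $\Av_Ng$ by $O(\|g\|_\infty S/N)$. By the Cauchy--Schwarz inequality and Parseval's identity, it is thus enough to prove
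\[
\sum_{(a,l)\ne(0,0)}|\widehat{\mathcal K}(a,l)|^2|\mathcal E_{a,l}|^2\le CD^{-2},\qquad
\mathcal E_{a,l}=\sum_j\chi_j\,e\big(ax_j+l(y+j\omega)\big).
\]

Let $a\ne0$. By~\eqref{D2}, the points $ah\omega$ with $|h|\le J$ are $cP^{-1}(|a|S)^{-3/2}$-separated. Squaring the sum as in Lemma~\ref{lem:weyl}, we get
\[
|\mathcal E_{a,l}|^2\le\frac CJ\sum_{|h|\le J}(1+J|ah\omega|_\T)^{-2}\le C|a|^{3/2}S^{-1/2}P^{-1}.
\]
These terms contribute $O(D^{7/2}S^{-1/2})=O(D^{-2})$.

For $a=0$ we have $|\mathcal E_{0,l}|\le C/(J|l\omega|_\T)$. The same separation argument gives $\sum_{0<|l|\le RP}|l\omega|_\T^{-2}\le CP^2R^3$ for $R\ge1$. Summing over $R=2^kD$, we see that these terms contribute $O(D^3S^{-2})$.
\end{proof}

\end{document}
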